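\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

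\title{Persistent currents in interacting lattice Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an interacting Bose gas on a three-dimensional periodic lattice of side length $L$ supports persistent currents. If the equilibrium state is set in motion with $k$ quanta of circulation, then under the many-body Schr\"odinger evolution its total current stays close to the quantized value for times exponentially long in $L$. The density is large and the coupling is small, but both are fixed as $L\to\infty$. The result is uniform in the temperature down to zero and allows for a disordered external potential. It follows from a proof of Bloch's picture of superflow: as a function of the current, the free energy has wells at the quantized values, separated by high barriers. The main tool is an exact Gaussian decomposition of the winding of the paths in the loop ensemble of the gas.
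\end{abstract}

\section{Introduction and main results}

\subsection{Overview}
A superfluid that has been set in motion around a ring keeps flowing for an extremely long time, as observed in liquid helium \cite{RD} and in atomic gases \cite{Ryu}. No conservation law protects this flow, and the equilibrium state carries no current. Bloch \cite{Bloch} explained the effect by local minima of the free energy at quantized values of the total current. In this paper we derive this picture, and the persistence of the flow, from the many-body Hamiltonian.

We consider the lattice Bose gas in the scaling of Fr\"ohlich, Knowles, Schlein, and Sohinger \cite{FKSS}. Let $\Lambda:=(\Z/L\Z)^3$. On the bosonic Fock space over $\ell^2(\Lambda)$, the Hamiltonian is
\begin{equation}\label{H}
H:=\bigoplus_{n\geq0}\bigg[\nu\sum_{i=1}^n\Big(-\frac{\Delta_i}2+u(x_i)+\kappa\Big)+\frac{\nu^2}2\sum_{i,j=1}^nv(x_i-x_j)\bigg]\,,\qquad\kappa:=-\rho\sum_xv(x)\,.
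\end{equation}
Here $\Delta$ is the lattice Laplacian, $1/\nu$ is the mass, $u$ is an external potential, and the particle density is approximately $\rho/\nu$. The choice $v(x)=\1_{x=0}$ gives the Bose--Hubbard model. The infinite-volume results of \cite{FKSS} concern the normal phase, with $\kappa>0$. We take $\kappa$ large and negative, and keep $\nu$ small but fixed.

The total current in the first coordinate direction and the \emph{circulation} are
\begin{equation}\label{J}
J:=\frac{\ii\nu}2\sum_{x\in\Lambda}\big(a^*_{x+e_1}a_x-a_x^*a_{x+e_1}\big)\,,\qquad Q:=\frac J{2\pi\rho L^2}\,.
\end{equation}
They do not commute with $H$, even when $u=0$. Let $\Gamma:=\ee^{-\beta H}/\tr\ee^{-\beta H}$ be the Gibbs state; for $\beta=\infty$ it is the normalized projection onto the ground states. We set the gas in motion by giving every particle the momentum $2\pi k/L$, $k\in\Z$, and then let it evolve:
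\begin{equation}\label{boost}
\sigma_k:=U^k\Gamma U^{-k}\,,\qquad U:=\exp\bigg(\frac{2\pi\ii}L\sum_xx_1a_x^*a_x\bigg)\,,\qquad\sigma_k(t):=\ee^{-\ii tH}\sigma_k\ee^{\ii tH}\,.
\end{equation}
The free energy of $\sigma_k$ exceeds that of $\Gamma$ by about $2\pi^2k^2\rho L$. We establish two facts, in which the constant $A$ can be made arbitrarily large.
\begin{enumerate}
\item[(a)] \emph{Quantization.} It costs a free energy of at least $A\rho L$ to move $Q$ away from the integers.
\item[(b)] \emph{Persistence.} In the state $\sigma_k(t)$, the circulation $Q$ remains close to $k$ for all $|t|\leq\ee^{A\rho L}$.
\end{enumerate}

Statement (a) says that the free energy is a strongly nonconvex function of the current. A bound on the superfluid density, that is, on the response of the equilibrium free energy to a twist, does not suffice for this, since such a response only detects the convex envelope. We need finer information on the paths in the loop ensemble.

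We cut imaginary time into slabs of unit length and fix the occupation numbers at the two ends of a slab. The net numbers of jumps across the edges form an integer flow. We show that, away from a sparse random set, this flow can be replaced \emph{exactly} by a real Gaussian flow with the same winding around the torus. Apart from an error that is superexponentially small in $L$, the winding is therefore a mixture of discrete Gaussians whose variance is nearly the largest one possible, $\rho L$ (Section \ref{sec:winding}). Poisson summation splits such a law into contributions of the individual values of the circulation, and a contour integral in a complex twist turns this splitting into (a) (Section \ref{sec:quant}). Since $H$ changes $J$ only in small steps, (b) follows by a bottleneck argument (Section \ref{sec:dyn}).

\subsection{Statement of the main results}

\begin{assumption}\label{ass}
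The interaction $v:\Z^3\to\R$ is even and finitely supported, and its Fourier transform $\hat v$ is strictly positive.
\end{assumption}

This assumption is in force throughout the paper.

\begin{definition}\label{regime}
A statement holds \emph{in the superfluid regime} if there is $c_0>0$ with the following property. For every $\rho\geq1/c_0$ there is $\nu_0>0$, and for every $\nu\in(0,\nu_0]$ there is $L_0$, such that the statement holds for all $L\geq L_0$, all $u:\Lambda\to\R$ with $\|u\|_\infty\leq c_0\rho$, and all $\beta\in[2,\infty]$. The numbers $c_0,\nu_0,L_0$ may depend on $v$ and on the constants fixed in the statement.
\end{definition}

\begin{theorem}[Persistent currents]\label{thm1}
Let $\delta\in(0,1/2)$ and $A\geq2$. In the superfluid regime, the following holds for all integers $|k|\leq A$.
\begin{itemize}
\item[(i)] For all $|t|\leq\ee^{A\rho L}$ we have $\tr\big(\sigma_k(t)\,|Q-k|\big)\leq\delta$. In particular,
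\[
\big|\tr(\sigma_k(t)J)-2\pi k\rho L^2\big|\leq2\pi\delta\rho L^2\,.
\]
\item[(ii)] Suppose that $\beta\leq A$, and let $P:=\1(|Q-k|\leq\delta)$. Then the conditioned Gibbs state $\tilde\sigma_k:=P\Gamma P/\tr(\Gamma P)$ satisfies, for all $t\in\R$,
\[
\big\|\ee^{-\ii tH}\tilde\sigma_k\ee^{\ii tH}-\tilde\sigma_k\big\|_1\leq|t|\,\ee^{-A\rho L}\,.
\]
\end{itemize}
\end{theorem}

The second theorem applies to arbitrary initial states. For a density matrix $\sigma$, define the excess free energy
\[
\cF(\sigma):=\tr(\sigma H)+\beta^{-1}\tr(\sigma\log\sigma)+\beta^{-1}\log\tr\ee^{-\beta H}\in[0,\infty]\,,
\]
which is understood as $\tr(\sigma H)-\inf\operatorname{spec}H$ if $\beta=\infty$. Let $P_k:=\1(k-\frac12\leq Q<k+\frac12)$ and $P_k(t):=\ee^{\ii tH}P_k\ee^{-\ii tH}$.

\begin{theorem}[Quantization and conservation of the circulation]\label{thm2}
Let $\delta\in(0,1/2)$ and $A\geq2$. In the superfluid regime, every density matrix $\sigma$ satisfies the following estimates.
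\begin{itemize}
\item[(i)] $\displaystyle\tr\big(\sigma\,\1(\dist(Q,\Z)\geq\delta)\big)\leq\frac{\cF(\sigma)+1}{A\rho L}$.
\item[(ii)] $\displaystyle\tr\big(\sigma\,(P_k(t)-P_k)^2\big)\leq\frac{\cF(\sigma)+1}{A\rho L}$ for all $k\in\Z$ and $|t|\leq\ee^{A\rho L}$.
\end{itemize}
\end{theorem}

\begin{remark}
These are statements about metastability. The matrix $H$ is real and $J$ is purely imaginary. Hence, whenever $H$ has simple spectrum at each particle number, the average of $\tr(\sigma_k(t)J)$ over infinite time is zero. Note also that for large $\rho$ the potential $u$ may be so strongly disordered that the one-particle operator $-\Delta/2+u$ is in the regime of complete Anderson localization \cite{AM}.
\end{remark}

\begin{remark}
The flow velocity in Theorem \ref{thm1} is of order $1/L$. Vortex nucleation theory \cite{LF} predicts that the logarithm of the lifetime is inversely proportional to the velocity, up to logarithmic factors. Our bound is of this order. We do not treat velocities that stay fixed as $L\to\infty$, temperatures near the critical one (which is expected to be of order $\rho$), or gases in the continuum.
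\end{remark}

\subsection{Related results}
The distinction between the equilibrium response to rotation and the metastability of superflow is explained in \cite{Leggett}. Superfluidity in the former sense was proved in Gross--Pitaevskii limits by Lieb, Seiringer, and Yngvason \cite{LSY} and, with disorder in one dimension, in \cite{KMSY}. Condensation in the thermodynamic limit is known for hard-core lattice bosons at half filling by reflection positivity \cite{KLS}, and has recently been obtained for the dilute hard-sphere gas at small positive temperature \cite{OAI}. These are equilibrium results. Derivations of effective equations, such as \cite{ESY}, describe the dynamics on bounded rescaled time intervals, in limits where the interaction depends on the particle number. Landau's criterion for translation-invariant gases is discussed in \cite{CDZ,Wre}. We know of no earlier proof of Bloch's barriers, or of exponentially long-lived superflow, for a Bose gas with a nonconserved current at fixed density and fixed short-range interaction.

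Several of our tools have a history. Loop ensembles for Bose gases are due to Ginibre \cite{Gin}, and the link between winding and superfluidity is due to Pollock and Ceperley \cite{PC}. Section \ref{sec:extract} can be viewed as a local version, for edge currents, of the classical field limit of \cite{FKSS}. The splitting of a weight by auxiliary random variables follows \cite{ES}; Gaussian mixtures are used for height functions in \cite{AHPS}, see also \cite{DEG}. Section \ref{sec:erase} is a probabilistic counterpart of the treatment of integer constraints in \cite{Guth,FS}. Short time slabs and joint exponential bounds on defects also appear in \cite{OAI}. For bottleneck arguments in quantum many-body dynamics, see \cite{YNL,RPBK}.

\section{The path representation and a priori estimates}

\subsection{Notation and conventions}
It suffices to consider the case where $\beta=p$ is an even integer. Indeed, any finite $\beta\geq2$ equals $p\tau$ with $p$ even and $\tau\in[1,2)$. The operator $\tau H$ is of the form \eqref{H} with parameters $(\tau\nu,\tau\rho,v/\tau,u)$ and has the same $Q$. All choices below are uniform in $\tau$ and $p$. The case $\beta=\infty$ then follows by letting $\beta\to\infty$ at fixed $L$.

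The parameters are chosen in the order
\begin{equation}\label{order}
\gamma\text{ small},\quad\eps\text{ small},\quad\rho\text{ large},\quad F\text{ large},\quad\nu\text{ small},\quad L\text{ large},
\end{equation}
each depending on the previous ones. Here $\gamma\leq1/32$, $\eps$, and $F$ are auxiliary, and $c_0$ is chosen after $\eps$. Every statement below is subject to this convention. The constants $C,c>0$ depend only on $v$, unless a subscript indicates otherwise.

Let $n_x:=a_x^*a_x$, $N:=\sum_xn_x$, and $r_x:=\nu n_x$. Let $\cE$ be the set of edges of $\Lambda$, oriented in the positive coordinate directions. Completing the square and dropping a constant, we get
\begin{equation}\label{HV}
H=-\frac\nu2\sum_{xy\in\cE}(a_x^*a_y+a_y^*a_x)+V\,,\quad V=\sum_xV_x\,,\quad V_x:=\frac12(r_x-\rho_x)\sum_yv(x-y)(r_y-\rho_y)\,,
\end{equation}
where $\rho_x:=\rho-(v^{-1}*(3+u))(x)$. The convolution inverse $v^{-1}$ is summable uniformly in $L$, because $1/\hat v$ is smooth. Thus $|\rho_x-\rho|\leq\eps\rho/2$ if $c_0$ is small.

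With $T:=\frac\nu2\sum_xa_{x+e_1}^*a_x$ we have $J=\ii(T-T^*)$. For $z\in\mathbb C$, set
\[
H(z):=H-(\ee^{\ii z/L}-1)T-(\ee^{-\ii z/L}-1)T^*\,,\qquad K:=T+T^*\,,\qquad\cJ:=2\pi Q\,,\qquad S:=\rho L\,.
\]
Then $H(z)^*=H(\bar z)$ and $U^kHU^{-k}=H(2\pi k)$. We use the Schatten norms $\|\cdot\|_q$ and the relative norm
\[
\|X\|_*:=\|X\|_p/\|\ee^{-H}\|_p\,.
\]
Matrix elements refer to the occupation number basis. Since $p$ is even, expanding $\tr(X^*X)^{p/2}$ shows that
\begin{equation}\label{entry}
|X_{n'n}|\leq Y_{n'n}\text{ for all }n,n'\quad\Longrightarrow\quad\|X\|_*\leq\|Y\|_*\,.
\end{equation}
We also use the matrix inequalities \cite[Section IX.3]{Bhatia}
\begin{equation}\label{GT}
\|\ee^X\|_q\leq\|\ee^{\re X}\|_q\,,\qquad\|\ee^{Y+Z}\|_q\leq\|\ee^Y\ee^Z\|_q\,,
\end{equation}
where $q\geq1$, $\re X:=(X+X^*)/2$, and $Y,Z$ are self-adjoint. The operators to which we apply them commute with $N$, so we may first restrict to the finite-dimensional space $N\leq N_0$ and then let $N_0\to\infty$.

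\subsection{The path representation}
Forgetting the particle labels in the Ginibre representation, we describe a configuration in a slab by its jumps $\omega=(\omega_e)_{e\in\cE}$. Here $\omega_e$ is a finite set of times in $(0,1)$, each with a sign that gives the direction of the jump across $e$. Let $m_e$ be the number of jumps, $j_e(\tau)$ their signed number up to time $\tau$, $j_e:=j_e(1)$, and $m_x:=\sum_{e\ni x}m_e$. Let $\lambda(\dd\omega_e)$ be the measure that gives each jump the weight $\frac12\dd\tau$. Thus
\[
\mathbb P_r(\dd\omega_e):=\ee^{-r}r^{m_e}\lambda(\dd\omega_e)
\]
is the law of two independent Poisson processes of rate $r/2$. For a flow $j\in\R^\cE$, let $\dv j$ be the net outflow, $|j|$ the Euclidean norm, and $w(j):=L^{-1}\sum_{e\parallel e_1}j_e$ the \emph{winding}.

For $n,n'\in\N^\Lambda$, the Dyson expansion in the hopping terms reads
\begin{equation}\label{path}
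(\ee^{-H(z)})_{n'n}=\int\mathbb W_{n'n}(\dd\omega)\,\ee^{\ii zw(j)}\,,\qquad\mathbb W_{n'n}(\dd\omega):=\1_{\dv j=n-n'}\,\ee^{-V(n)}\prod_x\Psi_x\prod_e\lambda(\dd\omega_e)\,,
\end{equation}
where, with $n(\tau):=n-\dv j(\tau)$,
\[
\Psi_x:=\1_{n_x(\cdot)\geq0}\,\exp\bigg(-\int_0^1\dd\tau\,\big[V_x(n(\tau))-V_x(n)\big]\bigg)\prod_{\text{jumps }\tau\text{ at }x}\sqrt{\nu\max\{n_x(\tau-),n_x(\tau+)\}}\,.
\]
The same expansion applies to edge-dependent hopping amplitudes. It shows that a partition function does not decrease when complex amplitudes are replaced by their moduli (the diamagnetic inequality).

\subsection{A priori estimates}

\begin{lemma}\label{density}
Let $H'$ be obtained from $H$ by multiplying the hopping term of each edge $e$ by some $h_e\in[0,3]$ and adding $\sum_xb_xr_x-\alpha\sum_x(r_x-\rho_x)^2$, where $|b_x|\leq1$ and $0\leq\alpha\leq\frac14\min\hat v$. In the Gibbs state $\langle\cdot\rangle$ of $H'$ at inverse temperature $p$ we have, for all $x,y$,
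\[
\langle(r_x-\rho_x)^2\rangle\leq C\rho\,,\qquad|\langle r_x\rangle-\rho|\leq\eps\rho\,,\qquad\nu|\langle a_x^*a_y\rangle|\leq(1+\eps)\rho\,.
\]
\end{lemma}

\begin{proof}
Expanding in eigenvectors of $H'$ and using $E\geq1-\ee^{-E}$ gives the energy--entropy inequality
\begin{equation}\label{EE}
p\,\langle X^*[H',X]\rangle\geq\langle X^*X\rangle-\langle XX^*\rangle\,.
\end{equation}
Let $v':=v-2\alpha\1_{\{0\}}$, $D_x:=\sum_yv'(x-y)(r_y-\rho_y)$, and $\bar r:=\max_y\langle r_y\rangle<\infty$.

First let $X$ be the isometry that raises $n_x$ by one. The right-hand side of \eqref{EE} is then nonnegative. The diagonal part of $X^*H'X-H'$ is $\nu(D_x+b_x+\nu v'(0)/2)$. Its off-diagonal entries are nonpositive, while the Gibbs state has nonnegative entries. Hence $\langle D_x\rangle\geq-C$. Next, $X=a_x$ gives
\[
\big\langle r_x(D_x+b_x-\nu v'(0)/2)\big\rangle\leq\frac1p+\frac\nu2\sum_{y\sim x}h_{xy}\langle a_x^*a_y\rangle\leq1+9\bar r\,.
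\]
Together, these bounds give $\langle(r_x-\rho_x)D_x\rangle\leq C(\rho+\bar r)$.

Fix $x_0$ and let $\phi_x:=\ee^{-c\dist(x,x_0)}$. Since $v'$ has finite range and $\hat v'\geq\frac12\min\hat v$, for small $c$ we have
\[
\sum_x\phi_x^2(r_x-\rho_x)D_x\geq\tfrac14\min\hat v\,\sum_x\phi_x^2(r_x-\rho_x)^2\,.
\]
Therefore $\langle(r_{x_0}-\rho_{x_0})^2\rangle\leq C(\rho+\bar r)$ for all $x_0$. This forces $\bar r\leq2\rho$ and proves the first bound. The other two follow by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{kinetic}
The function $\psi(h):=\frac1p\log\tr\ee^{-p(H-(h-1)K)}$ satisfies $|\psi'(h)-\rho L^3|\leq6\eps\rho L^3$ for $h\in[\frac12,3]$.
\end{lemma}

\begin{proof}
The upper bound on $\psi'=\langle K\rangle$ follows from Lemma \ref{density}. For the lower bound, $H+K\geq\sum_x[c(r_x-\rho_x)^2-2r_x]$ implies
\[
L^{-3}\psi(0)\leq2(1+\eps/2)\rho+C+p^{-1}\log\nu^{-1}\,.
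\]
To estimate $\psi(\frac12)$, write the trace as an integral over coherent states $\phi\in\mathbb C^\Lambda$ and apply Jensen's inequality. Keep only the region where $\nu|\phi_x|^2\in[\rho_x,\rho_x+1]$ and $|\arg\phi_x|\leq\rho^{-1/2}$. It has measure $(\pi\nu\sqrt\rho)^{-1}$ per site, and on it the expectation of $V$ is at most $CL^3$. Thus
\[
L^{-3}\psi(\tfrac12)\geq\tfrac52(1-\eps/2)\rho-C\log\rho+p^{-1}\log\nu^{-1}\,.
\]
By convexity, $\psi'(h)\geq2(\psi(\frac12)-\psi(0))\geq(1-6\eps)\rho L^3$.
\end{proof}

\begin{proposition}\label{expo}
For real $\theta,s,q$ in any fixed bounded set and $L$ large enough,
\begin{equation}\label{expobound}
\big\|\ee^{qS\cJ}\ee^{-H(\theta+\ii s)}\big\|_*\leq2\exp\Big(\frac S2\big[s^2+2q\theta+q^2+\gamma(s^2+\theta^2+q^2)\big]\Big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $z:=\theta+\ii s$ and $B:=qS\cJ=qJ/L$. The operator $Y(\tau):=\ee^{\tau B}\ee^{-\tau H(z)}$ solves $Y'=X(\tau)Y$ with $X(\tau):=B-\ee^{\tau B}H(z)\ee^{-\tau B}$. Write $Y(1)$ as the limit of the products $\prod_{i=1}^m\ee^{X(i/m)/m}$. H\"older's inequality and \eqref{GT} give
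\begin{equation}\label{ordered}
\|Y(1)\|_p^p\leq\sup_{\tau\in[0,1]}\tr\ee^{p\re X(\tau)}\,.
\end{equation}
All hopping terms commute with $J$, so
\[
\re X(\tau)=B-\re H(z)-\big(\cosh(\tau\ad_B)-1\big)V\,.
\]
The commutator of $J$ with $a_x$ or $a_x^*$ is a sum of two translates with coefficients of modulus $\nu/2$. Hence $\ad_J^m$ turns each quadratic or quartic monomial of $V$ into at most $8^m$ monomials with shifted indices and an extra factor of modulus $(\nu/2)^m$. Bounding these by the Cauchy--Schwarz inequality and summing over the sites, we obtain
\[
\pm\big(\cosh(\tau\ad_B)-1\big)V\leq\alpha\sum_x\big[(r_x-\rho_x)^2+\rho^2\big]\,,\qquad\alpha:=C\nu^2q^2/L^2\,.
\]
We insert this into \eqref{ordered} and apply the diamagnetic inequality. The coefficient of $T$ in $B-\re H(z)$ is $\ee^{\ii\theta/L}\cosh(s/L)+\ii q/L$, whose modulus is
\[
h=1+\frac{s^2+2q\theta+q^2}{2L^2}+O(L^{-4})\,.
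\]
By Lemma \ref{density}, the term proportional to $\alpha$ increases $\frac1p\log\tr$ by at most $C\alpha\rho^2L^3\leq\eps q^2S$. Thus $\log\|Y(1)\|_*\leq\psi(h)-\psi(1)+\eps q^2S$, and Lemma \ref{kinetic} gives the claim for $14\eps\leq\gamma$.
\end{proof}

\section{The Gaussian structure of the winding}\label{sec:winding}

This section contains the probabilistic part of the argument. A \emph{discrete Gaussian with parameter} $\Sigma$ is a probability measure on a set $w_0+\Z$ with weights proportional to $\ee^{-(w-w_1)^2/(2\Sigma)}$, where $w_0,w_1\in\R$ are arbitrary.

\begin{proposition}\label{gauss}
Let $A'>0$, and let $L$ be large enough depending also on $A'$. The image of $\mathbb W_{n'n}$ under $w$ is a sum $\mu_{n'n}+\tilde\mu_{n'n}$ of positive measures with the following properties.
\begin{itemize}
\item[(i)] $\mu_{n'n}$ is a mixture of discrete Gaussians with parameters $\Sigma\geq(1-8\gamma)S$.
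\item[(ii)] The matrix $R_{n'n}:=\tilde\mu_{n'n}(\R)$ satisfies $\|R\|_*\leq\ee^{-A'L}$.
\end{itemize}
\end{proposition}

It is essential that $A'$ may be chosen after $\rho$. For the proof we apply to $\omega$ a randomized procedure that tests sites, edges, and plaquettes in turn. It preserves the total mass and the winding.

\subsection{Extraction of a Gaussian weight}\label{sec:extract}
Fix $n,n'$ and write $r_x=\nu n_x$. Let $R_v\geq1$ bound the range of $v$. Let $\Lambda_x$ be the ball of radius $R_v$ around $x$, and $\cE_x$ the set of edges with an endpoint in $\Lambda_x$. Then $\Psi_x$ depends only on $(\omega_e)_{e\in\cE_x}$. We call
\begin{align*}
x\ \text{\emph{tame}}\quad&\text{if }|r_y-\rho|\leq3\eps\rho\text{ and }|n_y-n_y'|\leq F\text{ for all }y\in\Lambda_x\,,\\
\omega_e\ \text{\emph{regular}}\quad&\text{if }m_e\leq|j_e|+F\text{ and }|j_e(\tau)-\tau j_e|\leq F\text{ for all }\tau\,.
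\end{align*}
Regularity does not restrict the size of $j_e$. The following estimate is proved in Appendix \ref{appA}.

\begin{lemma}\label{skellam}
If $|r-\rho|\leq3\eps\rho$, then for all $l\in\Z$
\begin{equation}\label{sk}
\mathbb P_r(\omega_e\text{ regular},\,j_e=l)\geq\frac1{\sqrt{2\pi\rho}}\exp\Big(-\frac{l^2}{2\rho}-C\eps\Big(1+\frac{l^2}\rho\Big)\Big)\,.
\end{equation}
For $l^2\leq\rho/\sqrt\eps$, the reverse inequality holds with $-C$ replaced by $C$.
\end{lemma}

\emph{The sites.} Suppose that $\dv j=n-n'$, that $x$ is tame, and that $\omega_e$ is regular for all $e\in\cE_x$. Then $|n_y(\tau)-n_y|\leq7F$ for all $y\in\Lambda_x$ and all $\tau$. For small $\nu$ it follows that
\[
\big|\log\big(\Psi_x\,r_x^{-m_x/2}\big)\big|\leq C\nu F(m_x+\rho)\leq\sum_{e\in\cE_x}\eps(1+j_e^2/\rho)\,.
\]
Define
\[
\chi(\omega_e):=\1_{\omega_e\text{ regular}}\,\ee^{-\eps(1+j_e^2/\rho)}\,,\qquad\Psi_x^0:=\1_{x\text{ tame}}\,r_x^{m_x/2}\prod_{e\in\cE_x}\chi(\omega_e)\,.
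\]
We have shown that, $\mathbb W_{n'n}$-almost everywhere,
\begin{equation}\label{site}
\1_{x\text{ tame}}\prod_{e\in\cE_x}\chi(\omega_e)^2\leq\Psi_x^0/\Psi_x\leq1\,.
\end{equation}
We \emph{accept} each site $x$ independently with probability $\Psi_x^0/\Psi_x$, and \emph{reject} it otherwise. In \eqref{path}, this replaces $\Psi_x$ by $\Psi_x^0$ or by $\Psi_x-\Psi_x^0$.

\emph{The edges.} Let $e=yy'$ be an edge such that all $x$ with $e\in\cE_x$ were accepted, and let $N_e\leq C$ be the number of these $x$. Then $\omega_e$ is coupled to the rest of the configuration only through the constraint on $\dv j$. Integrating over $\omega_e$ at fixed $j_e=l$ gives the weight
\[
g_e(l):=\ee^{r_e}\,\ee^{-\eps N_e(1+l^2/\rho)}\,\mathbb P_{r_e}(\omega_e\text{ regular},\,j_e=l)\,,\qquad r_e:=\sqrt{r_yr_{y'}}\,.
\]
By Lemma \ref{skellam}, there are $\varsigma=(1-C\eps)\rho$ and $c_e>0$ such that
\begin{equation}\label{edge}
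\frac{c_e\ee^{-l^2/(2\varsigma)}}{g_e(l)}\leq1\quad\text{for all }l\,,\qquad\frac{c_e\ee^{-l^2/(2\varsigma)}}{g_e(l)}\geq1-C\sqrt\eps\quad\text{for }l^2\leq\rho/\sqrt\eps\,.
\end{equation}
We accept each such edge independently with probability equal to this ratio at $l=j_e$, and reject it otherwise. The accepted edges are called \emph{free}.

For every outcome of these tests, the resulting measure of $j$ has the form
\begin{equation}\label{form}
\Phi(j)\,\pi(\dd j)\,,\qquad\Phi(j):=\ee^{-|j|^2/(2\varsigma)}\,,
\end{equation}
where $\pi$ is the counting measure on $\{j\in\Z^\cE:\dv j=n-n'\}$ multiplied by a function of the coordinates that are not free. In particular, $\pi$ is invariant under translation by every divergence-free integer flow supported on free edges.

\subsection{Removal of the integer constraints}\label{sec:erase}
Suppose that $\pi$ is invariant under translation by a flow $f\neq0$, and set $\Phi_f(j):=\sum_{l\in\Z}\Phi(j+lf)$. Shifting $j$ in each term, we find for any function $G\geq0$
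\begin{equation}\label{unfold}
\int\pi(\dd j)\,\frac{\Phi(j)}{\Phi_f(j)}\sum_{l\in\Z}G(j+lf)=\int\pi(\dd j)\,G(j)\,.
\end{equation}

We go through the plaquettes in a fixed order, and test a plaquette if its four edges are currently free. Let $f$ be the unit flow around it. By Poisson summation,
\[
\vartheta(j):=\Phi_f(j)\Big/\int_\R\dd t\,\Phi(j+tf)\in[1-\eps,1+\eps]\,,
\]
and $\vartheta$ depends only on the scalar product of $j$ with $f$. We accept the plaquette with probability $(1-\eps)/\vartheta(j)$.

If it is accepted, we replace $j$ by $j+tf$, where $t\in\R$ is sampled with density proportional to $\Phi(j+tf)$. The new measure integrates a test function $G$ to
\[
(1-\eps)\int\pi(\dd j)\,\frac{\Phi(j)}{\Phi_f(j)}\int_\R\dd t\,(\Phi G)(j+tf)=(1-\eps)\int_0^1\dd t\int\pi(\dd j)\,(\Phi G)(j+tf)\,,
\]
by \eqref{unfold}. It is again of the form \eqref{form}. The new $\pi$ has all the previous invariances and is in addition invariant under $\R f$.

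If the plaquette is rejected, we keep $j$, and its four edges cease to be free. In this case $\pi$ is multiplied by $1-(1-\eps)/\vartheta$. This preserves its invariance under flows that vanish on those edges.

At the end, let $\cB\subset\Lambda$ consist of the rejected sites and of one vertex of each rejected edge or plaquette. Set $R_0:=R_v+2$. Let $\mathcal G(\cB)$ be the group of flows
\[
f=\mathsf m+\partial\mathsf h\,,
\]
where $\mathsf m$ is a divergence-free integer flow, $\mathsf h$ is a real function on plaquettes, $\partial$ is the boundary operator, and both $\mathsf m$ and $\mathsf h$ vanish within distance $R_0$ of $\cB$. By construction, \emph{for every outcome of the tests the final measure is of the form \eqref{form}, with $\pi$ invariant under $\mathcal G(\cB)$}. The winding has not changed, since $w(\partial\mathsf h)=0$.

\subsection{Sparsity of the rejections}
Let $\mathbb P$ be the path measure of $\tr\ee^{-pH}$, normalized to be a probability measure. It consists of $p$ consecutive slabs. We apply the above procedure to each slab, reading every second slab backwards in time, and obtain sets $\cB_1,\dots,\cB_p$.

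\begin{lemma}\label{sparse}
Let $\delta_*>0$. If $\eps$ is small enough, then for all $Z_1,\dots,Z_p\subset\Lambda$
\[
\mathbb P(Z_i\subset\cB_i\text{ for all }i)\leq\delta_*^{|Z_1|+\dots+|Z_p|}\,.
\]
\end{lemma}

\begin{proof}
In each slab, let $\bar r_x$ be the time average of $\nu n_x(\tau)$. We distinguish four types of \emph{faults}:
\begin{enumerate}
\item[(1)] an edge with $m_e>F/6$;
\item[(2)] an edge with $j_e^2>\rho/\sqrt\eps$;
\item[(3)] a site with $|\bar r_x-\rho|>2\eps\rho$;
\item[(4)] a rejected site, edge, or plaquette with no fault of type (1)--(3) within distance $R_0$.
\end{enumerate}
We claim that $M$ given distinct locations, in arbitrary slabs, all carry a fault of a given type with probability at most $(C\sqrt\eps)^M$.

For type (4), the absence of the other faults implies that the relevant sites are tame and the relevant $\omega_e$ are regular. By \eqref{site}, \eqref{edge}, and the bound on $\vartheta$, each of these tests fails with probability at most $C\sqrt\eps$, conditionally on the paths and on all earlier tests.

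For the other types we use exponential moments. Inserting a factor $\ee^{m_e}$, $\ee^{\pm j_e/\sqrt\rho}$, or $\ee^{\pm\bar r_x}$ at each of the $M$ locations replaces $H$ in the $i$-th slab by an operator $H_i$. Its real part is of the form considered in Lemma \ref{density}, with $h_e=\ee$, $h_e=\cosh\rho^{-1/2}$, or $b_x=\mp1$ at these locations. By H\"older's inequality and \eqref{GT},
\[
\tr\prod_{i=1}^p\ee^{-H_i}\leq\prod_{i=1}^p\big(\tr\ee^{-p\re H_i}\big)^{1/p}\,.
\]
We interpolate linearly between $H$ and $\re H_i$, and bound the logarithmic derivative of the trace by Lemma \ref{density}. With sums over the $M$ locations and any choice of signs, this gives
\[
\mathbb E\,\ee^{\sum m_e}\leq\ee^{4\rho M}\,,\qquad\mathbb E\,\ee^{\sum\pm j_e/\sqrt\rho}\leq\ee^{2M}\,,\qquad\mathbb E\,\ee^{\sum\pm(\bar r_x-\rho)}\leq\ee^{\eps\rho M}\,.
\]
Markov's inequality proves the claim, provided that $F\geq30\rho$.

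Every point of $\cB_i$ lies within distance $R_0+2$ of a fault in slab $i$. Let $M:=\sum_i|Z_i|$. There are at most $C^M$ ways to assign a nearby fault to each of the given points, and each assignment involves at least $cM$ distinct faults of one type. The probability in the lemma is therefore at most $C^M(C\sqrt\eps)^{cM}$.
\end{proof}

\subsection{Proof of Proposition \ref{gauss}}
Among all flows of winding one, the constant flow has the smallest value of $|f|^2$, namely $1/L$. The following deterministic lemma, proved in Appendix \ref{appB}, says that the restriction to $\mathcal G(\cB)$ costs little.

\begin{lemma}\label{flow}
There is $\delta_*>0$, depending only on $\gamma$ and $R_0$, with the following property. For every $A'>0$ and large enough $L$, there is a family $\mathcal Z$ of subsets of $\Lambda$ such that
\begin{itemize}
\item[(i)] $\sum_{Z\in\mathcal Z}\delta_*^{|Z|}\leq\ee^{-A'L}$;
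\item[(ii)] if $\cB$ contains no member of $\mathcal Z$, then there is $f\in\mathcal G(\cB)$ with $w(f)=1$ and $|f|^2\leq(1+7\gamma)/L$.
\end{itemize}
\end{lemma}

Choose $\eps$ according to Lemma \ref{sparse} for this $\delta_*$. Let $\tilde\mu_{n'n}$ be the contribution of the outcomes for which $\cB$ contains a member of $\mathcal Z$, and $\mu_{n'n}$ that of the other outcomes.

For an outcome of the second kind, take $f$ from Lemma \ref{flow}. By \eqref{unfold}, the measure \eqref{form} is a mixture of the probability measures on the sets $j+\Z f$ with weights proportional to $\Phi$. Under each of them, $w$ is a discrete Gaussian with parameter $\varsigma/|f|^2\geq(1-8\gamma)S$. This proves (i).

The weights in \eqref{path} are invariant under time reversal, so that $R^*$ corresponds to a slab read backwards. Hence
\[
\|R\|_*^p=\frac{\tr(R^*R)^{p/2}}{\tr\ee^{-pH}}=\mathbb P(\text{every }\cB_i\text{ contains a member of }\mathcal Z)\leq\bigg(\sum_{Z\in\mathcal Z}\delta_*^{|Z|}\bigg)^p\,,
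\]
which proves (ii).\qed

\section{Quantization of the current}\label{sec:quant}

Our goal here is the following estimate, from which both theorems will be deduced.

\begin{proposition}\label{barrier}
Let $\eta\in(0,1)$ and $A\geq1$. If $\gamma$ is small enough depending on $\eta$ and $A$, then
\[
\big\|\1(\dist(\cJ,2\pi\Z)\geq4\eta)\,\ee^{-H}\big\|_*\leq\ee^{-AS}\,.
\]
\end{proposition}

Set $b:=1+2\gamma$ and $s_0:=1/\gamma$. For $y\in\R$ we introduce
\[
G(y):=\int_{-s_0}^{s_0}\dd s\,\ee^{-bSs^2/2}\,\ee^{-H(y+\ii s)}\,.
\]
This integral is a truncated Gaussian deconvolution of the function $y\mapsto\ee^{-H(y)}$. We first show that it is sharply concentrated near $2\pi\Z$.

\begin{lemma}\label{valley}
If $y$ lies in a fixed bounded set and $\dist(y,2\pi\Z)\geq\eta$, then $\|G(y)\|_*\leq C_\gamma\,\ee^{-\eta^2S/(40\gamma)}$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{gauss} with $A':=6\rho/\gamma^2$, and split $\ee^{-H(z)}=M(z)+R(z)$ according to $\mu_{n'n}+\tilde\mu_{n'n}$. For every $a>0$ we have $|R(y+\ii s)|\leq\frac12(aR+a^{-1}\ee^{-H(2\ii s)})$ entrywise. Using \eqref{entry} and \eqref{expobound} and optimizing over $a$, we get for $|s|\leq s_0$
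\[
\|R(y+\ii s)\|_*\leq\|R\|_*^{1/2}\,\|\ee^{-H(2\ii s)}\|_*^{1/2}\leq2\ee^{-S/\gamma^2}\,.
\]

To treat $M$, let $D(z)$ be the expectation of $\ee^{\ii zw}$ under a discrete Gaussian with parameter $\Sigma\geq(1-8\gamma)S$. By Poisson summation,
\[
D(z)=\sum_{l\in\Z}D_l(z)\,,\qquad D_l(z):=\mathrm{const}\cdot\ee^{2\pi\ii lw_0}\exp\Big(\ii(z-2\pi l)w_1-\frac\Sigma2(z-2\pi l)^2\Big)\,.
\]
On the imaginary axis the term $l=0$ dominates, so that
\[
|D_l(\theta+\ii s)|\leq2D(\ii s)\,\ee^{-\Sigma(\theta-2\pi l)^2/2}\,.
\]
We have to integrate the entire function $\ee^{bS(z-y)^2/2}D_l(z)$ from $y-\ii s_0$ to $y+\ii s_0$. For each $l$, we push this segment horizontally away from $2\pi l$ by the distance $\tau_0:=\eta/(10\gamma)$. Let $d_l:=|y-2\pi l|\geq\eta$. At horizontal displacement $\tau\in[0,\tau_0]$ and height $s$, the modulus of the integrand is at most $2\ee^{-bSs^2/2}D(\ii s)$ times
\[
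\exp\Big(\frac S2\big[b\tau^2-(1-8\gamma)(d_l+\tau)^2\big]\Big)\leq\exp\Big(-\frac S4(d_l\tau+d_l^2)\Big)\,.
\]
Here we used $10\gamma\tau\leq d_l$ and $\gamma\leq1/32$. Adding the vertical and the two horizontal segments and summing over $l$, we find
\[
\bigg|\int_{-s_0}^{s_0}\dd s\,\ee^{-bSs^2/2}D(y+\ii s)\bigg|\leq C\ee^{-\eta\tau_0S/4}\int_{-s_0}^{s_0}\dd s\,\ee^{-bSs^2/2}D(\ii s)+C\tau_0\,\ee^{-bSs_0^2/2}\sum_\pm D(\pm\ii s_0)\,.
\]
This inequality passes to mixtures. It therefore holds entrywise with $M(y+\ii s)$ on the left and $\ee^{-H(\ii s)}$ in place of $D(\ii s)$ on the right. Since $\ee^{-bSs^2/2}\|\ee^{-H(\ii s)}\|_*\leq2\ee^{-\gamma Ss^2/2}$ by \eqref{expobound}, the lemma follows from \eqref{entry}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
Let $y_*:=2\sqrt{A+1}$. By \eqref{expobound} with $q=\pm y_*$ and $\theta=s=0$,
\[
\|\1(|\cJ|\geq y_*)\,\ee^{-H}\|_*\leq4\ee^{-(A+1)S}\,.
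\]
It remains to consider finitely many projections $\Pi:=\1(|\cJ-y_0|\leq\eta)$, with $|y_0|\leq y_*$ and $\dist(y_0,2\pi\Z)\geq4\eta$. Define the entire operator-valued functions
\[
E_y(z):=\ee^{bS(z^2-2yz)/2}\,\Pi\,\ee^{-H(z)}\,.
\]
We have $\|\Pi\ee^{\theta S\cJ}\|\leq\ee^{S(\theta y_0+\eta|\theta|)}$. Thus \eqref{expobound} with $q=-\theta$ gives
\begin{equation}\label{Ebound}
\|E_y(\theta+\ii s)\|_*\leq2\exp\Big(\frac S2\big[-\gamma s^2+4\gamma\theta^2+2\theta(y_0-by)+2\eta|\theta|\big]\Big)\,.
\end{equation}

Let $y_\pm:=(y_0\pm2\eta)/b$. Let $\mathcal C_+$ and $\mathcal C_-$ be the right and left halves of the positively oriented boundary of the rectangle $|\theta|\leq\eta/(4\gamma)$, $|s|\leq s_0$. Since $\partial_yE_y(z)=-bSzE_y(z)$, Cauchy's formula for $E_{y_+}(0)$ can be written as
\begin{equation}\label{Cauchy}
2\pi\ii\,\Pi\ee^{-H}=\sum_\pm\int_{\mathcal C_\pm}\frac{\dd z}z\,E_{y_\pm}(z)-bS\int_{y_-}^{y_+}\dd y\int_{\mathcal C_-}\dd z\,E_y(z)\,.
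\end{equation}
On $\mathcal C_\pm$, and for $y=y_\pm$, the bracket in \eqref{Ebound} is at most $-\gamma s^2-\eta|\theta|\leq-\eta^2/(4\gamma)$.

In the last term of \eqref{Cauchy}, we replace $\mathcal C_-$ by the polygonal path through $\ii s_0$, $y+\ii s_0$, $y-\ii s_0$, $-\ii s_0$. On its horizontal parts, the bracket in \eqref{Ebound} is at most $-1/(2\gamma)$ if $\gamma$ is small. Its vertical part contributes $-\ii\ee^{-bSy^2/2}\,\Pi G(y)$. For small $\gamma$ we have $|y-y_0|\leq3\eta$, so Lemma \ref{valley} applies. Altogether,
\[
\|\Pi\ee^{-H}\|_*\leq C_{\gamma,\eta}\,S\,\ee^{-\eta^2S/(40\gamma)}\,.
\]
We conclude by choosing $\gamma$ so small that $\eta^2/(40\gamma)\geq A+1$.
\end{proof}

\section{The dynamics: proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:dyn}

We begin with two lemmas. The first converts bounds in the norm $\|\cdot\|_*$ into bounds in terms of the free energy. The second is the bottleneck estimate.

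\begin{lemma}\label{free}
Let $\sigma$ be a density matrix and let $Y,Z$ commute with $N$.
\begin{itemize}
\item[(i)] If $Z\geq1$ and $\|Z\ee^{-H}\|_*\leq2$, then $\tr(\sigma\log Z)\leq\cF(\sigma)+1$.
\item[(ii)] If $\|Y\|\leq1$ and $\|Y\ee^{-H}\|_*\leq\ee^{-B}$ with $B>0$, then $\tr(\sigma Y^*Y)\leq(\cF(\sigma)+1)/B$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{GT}, $\tr\ee^{-p(H-\log Z)}\leq2^p\tr\ee^{-pH}$, and (i) follows from the Gibbs variational principle for $H-\log Z$. For (ii), take $Z:=(1+\ee^{2B}Y^*Y)^{1/2}$. Then $\|Z\ee^{-H}\|_p^2=\|\ee^{-H}Z^2\ee^{-H}\|_{p/2}\leq2\|\ee^{-H}\|_p^2$, and $\log Z\geq B\,Y^*Y$ by concavity of the logarithm.
\end{proof}

\begin{lemma}\label{comm}
Let $\delta>0$ and $A\geq1$, and let $\gamma$ be small enough. If both endpoints of an interval $I$ have distance at least $\delta$ from $\Z$, then $P:=\1(Q\in I)$ satisfies $\|[H,P]\ee^{-H}\|_*\leq\ee^{-AS}$.
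\end{lemma}

\begin{proof}
In the momentum basis, $J$ is a sum of one-particle contributions of modulus at most $\nu$. Each term of $H$ changes at most two momenta, and hence changes $J$ by at most $4\nu$. Thus $[H,P]=[H,P]\Pi$ with $\Pi:=\1(\dist(Q,\Z)\geq\delta/2)$. At particle number $N$, the norm of $[H,P]$ is at most $C(\rho L^3+\nu N)^2$. Distinguishing $\nu N\leq L^4$ and $\nu N>L^4$, we get
\[
\|[H,P]\ee^{-H}\|_*\leq CL^8\,\|\Pi\ee^{-H}\|_*+C\ee^{-L^4/2}\,\|\ee^{\nu N-H}\|_*\,.
\]
The last norm is at most $\ee^{2\rho L^3}$ by Lemma \ref{density}. It remains to apply Proposition \ref{barrier} with $A+1$ in place of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Part (i) follows from Proposition \ref{barrier} and Lemma \ref{free} (ii). For (ii), let $Y:=P_k(t)-P_k$, so that $\|Y\|\leq1$ and
\[
Y\ee^{-H}=\ii\int_0^t\dd\tau\,\ee^{\ii\tau H}\,[H,P_k]\ee^{-H}\,\ee^{-\ii\tau H}\,.
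\]
By Lemma \ref{comm} with $2A$ in place of $A$, we have $\|Y\ee^{-H}\|_*\leq|t|\ee^{-2AS}\leq\ee^{-AS}$. Lemma \ref{free} (ii) gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We start with (i). The states $\sigma_k(t)$ and $\Gamma$ have the same entropy, and $\tr(\Gamma J)=0$. By conservation of energy and Lemma \ref{density},
\begin{equation}\label{cost}
\cF(\sigma_k(t))=\tr\big(\Gamma\,(H(-2\pi k)-H)\big)=\big(1-\cos(2\pi k/L)\big)\tr(\Gamma K)\leq20A^2S\,.
\end{equation}
Next, we apply \eqref{expobound} with $\theta=2\pi k$, $s=0$, and $q=\pm\pi$. Together with H\"older's inequality, it gives for small $\gamma$
\begin{equation}\label{initial}
\tr\big(\sigma_k(1-P_k)\big)\leq\|(1-P_k)\ee^{-H(2\pi k)}\|_*^2\leq16\,\ee^{-\pi^2S(1-\gamma-4\gamma k^2)}\leq\ee^{-S}\,.
\end{equation}
Let $\zeta>0$ be arbitrary. We use Theorem \ref{thm2} with $\delta/3$ in place of $\delta$ and $\max\{A,21A^2/\zeta\}$ in place of $A$. By \eqref{cost}, its right-hand sides are at most $\zeta$. For $|t|\leq\ee^{AS}$, part (ii) of that theorem and \eqref{initial} give $\|(1-P_k(t))\sigma_k^{1/2}\|_2\leq2\sqrt\zeta$. Combining this with part (i) for the state $\sigma_k(t)$, we obtain
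\begin{equation}\label{prob}
\tr\big(\sigma_k(t)\,\1(|Q-k|\geq\delta/3)\big)\leq5\zeta\,.
\end{equation}

It remains to control large values of $Q$. For fixed $q\geq1$, the operator $Z:=1+\ee^{qS(|\cJ|-q)}$ satisfies $\|Z\ee^{-H}\|_*\leq2$ by \eqref{expobound}. Lemma \ref{free} (i) and \eqref{cost} then give $\tr(\sigma_k(t)(|\cJ|-q)_+)\leq21A^2/q$. Since $|Q|\leq|\cJ|$, we deduce from \eqref{prob} that
\[
\tr\big(\sigma_k(t)|Q-k|\big)\leq\frac\delta3+5(q+A)\zeta+\frac{21A^2}q\,.
\]
Choosing first $q$ large and then $\zeta$ small proves (i).

We turn to (ii). Part (i), with $\delta/2$ in place of $\delta$, gives $\tr(\sigma_kP)\geq1/2$. The relative entropy of $\sigma_k$ with respect to $\Gamma$ equals $p\cF(\sigma_k)$, and it does not increase under the measurement of $P$. Hence $p\cF(\sigma_k)\geq-\frac12\log\tr(\Gamma P)-\log2$. Using \eqref{cost} and $p\leq A$, we get $\tr(\Gamma P)\geq\frac14\ee^{-40A^3S}$. By H\"older's inequality,
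\[
\|[H,\tilde\sigma_k]\|_1\leq\frac{2\,\|[H,P]\Gamma^{1/2}\|_2}{\sqrt{\tr(\Gamma P)}}\leq4\ee^{20A^3S}\,\|[H,P]\ee^{-H}\|_*\,.
\]
Lemma \ref{comm}, with $21A^3$ in place of $A$, bounds the right-hand side by $\ee^{-AS}$. Integration in time completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma \ref{skellam}}\label{appA}

Let $\mathsf p_l:=\mathbb P_r(j_e=l)=\ee^{-r}I_l(r)$, where $I_l$ is the modified Bessel function. The upper bound for $l^2\leq\rho/\sqrt\eps$ follows from the local central limit theorem, which also gives $\mathsf p_0\geq\ee^{-C\eps}(2\pi\rho)^{-1/2}$.

For the lower bound we may assume $l\geq0$. The sequence $(\mathsf p_l)$ is log-concave, being a convolution of two log-concave sequences, so the ratios $\mathsf q_l:=\mathsf p_l/\mathsf p_{l+1}$ are nondecreasing. The Bessel recursion then gives
\[
2\sinh\log\mathsf q_l\leq\mathsf q_l-1/\mathsf q_{l+1}=2(l+1)/r\,.
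\]
Therefore $\log\mathsf q_l\leq(l+1)/r$ and $\mathsf p_l\geq\mathsf p_0\,\ee^{-l(l+1)/(2r)}$. Since $l\leq\eps l^2+1/\eps$ and $\rho$ is large, this is \eqref{sk} without the requirement of regularity.

A configuration with exactly one forward jump in each of the $l$ intervals $((i-1)/l,i/l)$, and no other jumps, is regular for $F\geq1$. This event has probability $\ee^{-r}(r/2l)^l$, which exceeds the right-hand side of \eqref{sk} as soon as $l\geq l_0(\rho)$. For the finitely many $l<l_0(\rho)$, the conditional probability of regularity given $j_e=l$ tends to one as $F\to\infty$, uniformly in $r$.\qed

\section{Proof of Lemma \ref{flow}}\label{appB}

We work on the dual lattice $\Lambda^*:=\Lambda+(\frac12,\frac12,\frac12)$. There, flows are functions on faces, $\mathsf h$ is a function on edges, and $\partial$ becomes the coboundary operator $\dd$. Let $R_1:=R_0+3$. It suffices that $\mathsf m$ and $\mathsf h$ vanish on every cell of $\Lambda^*$ whose vertices are all within distance $R_1$ of $\cB$.

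\emph{Step 1: removal of long obstacles.} A self-avoiding closed path in $\Lambda^*$ of length $\ell\geq L$ is called \emph{dense} for a set $\cB'$ if at least $\gamma\ell/2$ of its vertices are within distance $R_1$ of $\cB'$. Start with $\cB'=\cB$. As long as there is a dense path, choose one and delete from $\cB'$ all points within distance $R_1$ of it. At least $c\gamma\ell$ points are deleted. We abort the procedure if the total length of the chosen paths reaches $A'L$.

Let $\mathcal Z$ consist of all sets of deleted points that can occur in an aborted run. There are at most $L^3C^\ell$ choices of a path of length $\ell$ together with a subset of its $R_1$-neighbourhood. The sets deleted in different steps are disjoint. Thus, for $\delta_*$ small depending only on $\gamma$ and $R_0$,
\[
\sum_{Z\in\mathcal Z}\delta_*^{|Z|}\leq\ee^{-A'L}\sum_{i\geq1}\bigg(\sum_{\ell\geq L}L^3(\ee C)^\ell\delta_*^{c\gamma\ell}\bigg)^i\leq\ee^{-A'L}\,.
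\]
From now on, suppose that $\cB$ contains no member of $\mathcal Z$. The procedure then ends with a set $\cB'$ that has no dense path, and with a union $\mathcal L$ of at most $A'$ paths, of total length at most $A'L$.

\emph{Step 2: a flow that avoids $\cB'$.} Call an edge of $\Lambda^*$ \emph{blocked} if both of its endpoints are within distance $R_1$ of $\cB'$. Let $\dd x_i(e)\in\{0,\pm1\}$ be the increment of the $i$-th coordinate along an oriented edge $e$. For $i=2,3$, set $\mathsf c_i(e):=0$ if $e$ is blocked and $\mathsf c_i(e):=\gamma+|\dd x_i(e)|$ otherwise.

The sum of $\mathsf c_i-\dd x_i$ along any closed path is nonnegative. It is enough to check this for self-avoiding paths. If the length $\ell$ is less than $L$, then $\sum\dd x_i=0$. If $\ell\geq L$, fewer than $\gamma\ell/2$ edges are blocked, and the sum is at least $\gamma\ell(1-\gamma/2)-\gamma\ell/2\geq0$.

We may therefore define $\psi_i(x)$ as the minimum of this sum over the paths from a fixed vertex to $x$. Then $\varphi_i:=x_i+\psi_i$ takes values in $\R/L\Z$ and satisfies $|\dd\varphi_i|\leq\mathsf c_i$. By multilinear interpolation of $\psi_i$, we obtain a map $\varphi=(\varphi_2,\varphi_3)$ from $(\R/L\Z)^3$ to $\mathbb T:=(\R/L\Z)^2$. It is homotopic to the coordinate projection and satisfies $|\partial_a\varphi_i|\leq\gamma+\1_{a=i}$.

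Let $\Omega$ be the constant area form on $\mathbb T$ with total mass one, and define $f_0(P):=\int_P\varphi^*\Omega$ for each face $P$. Then $f_0$ is divergence-free, and its flux through each plane $x_1=\mathrm{const}$ is one. The bounds on $\partial_a\varphi_i$ give
\begin{equation}\label{f0}
w(f_0)=1\,,\qquad\|f_0\|_\infty\leq2L^{-2}\,,\qquad|f_0|^2\leq(1+6\gamma)/L\,.
\end{equation}

\emph{Step 3: a potential for $f_0$.} The set $\varphi(\mathcal L)$ consists of at most $A'$ curves of total length at most $2A'L$. Hence there are $\zeta>0$, depending only on $A'$, and a point $o\in\mathbb T$ at distance at least $2\zeta L$ from $\varphi(\mathcal L)$. We may assume that $o$ lies on the image of no edge. By translating and rescaling a fixed form on the punctured unit torus, we find a primitive $\alpha$ of $\Omega$ on $\mathbb T\setminus\{o\}$ such that $|\alpha|\leq C_{A'}/L$ at distance at least $\zeta L$ from $o$. Set
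\[
\mathsf h_0(e):=\int_e\varphi^*\alpha\,,\qquad\mathsf m:=f_0-\dd\mathsf h_0\,.
\]
By Stokes' theorem, $\mathsf m(P)$ is the winding number of $\varphi(\partial P)$ around $o$. Thus $\mathsf m$ is a divergence-free integer flow. On a cell whose edges are all blocked, $\varphi$ is constant, so $\mathsf h_0$ and $\mathsf m$ vanish. Within distance $2\sqrt L$ of $\mathcal L$ we have $\mathsf m=0$ and $|\mathsf h_0|\leq C_{A'}/L$.

\emph{Step 4: a logarithmic cutoff around $\mathcal L$.} Let $\xi(e)\in[0,1]$ be the function of the distance $D$ from the midpoint of $e$ to $\mathcal L$ that equals one for $D\leq2R_1+2$, vanishes for $D\geq\sqrt L$, and is linear in $\log D$ in between. Define
\[
\mathsf h:=(1-\xi)\mathsf h_0\,,\qquad f:=\mathsf m+\dd\mathsf h=f_0-\dd(\xi\mathsf h_0)\,.
\]
Consider a cell whose vertices are all within distance $R_1$ of $\cB$. Either all of its edges are blocked, or it has a vertex within distance $2R_1$ of $\mathcal L$. In both cases $\mathsf m$ and $\mathsf h$ vanish on it. Hence $f\in\mathcal G(\cB)$, and $w(f)=w(f_0)=1$.

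On a face at distance $D\leq2\sqrt L$ from $\mathcal L$ we have $\dd\mathsf h_0=f_0$, and therefore
\[
|\dd(\xi\mathsf h_0)(P)|\leq\frac2{L^2}+\frac{C_{A'}}{L(1+D)\log L}\,.
\]
On all other faces $\dd(\xi\mathsf h_0)$ vanishes. At most $C_{A'}L(1+D)^2$ faces lie within distance $D$ of $\mathcal L$. Summing over dyadic values of $D$, we obtain $|f-f_0|^2\leq C_{A'}/(L\log L)$. Together with \eqref{f0}, this gives $|f|^2\leq(1+7\gamma)/L$ for large $L$.\qed

\end{document}
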